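\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A closed self-shrinker without any symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed embedded self-shrinkers for mean curvature flow in $\R^3$, of every sufficiently large genus, which are preserved by no isometry except the identity. More generally, every finite subgroup of $O(3)$ other than the seven polyhedral groups is the full symmetry group of a closed embedded self-shrinker. The surfaces consist of two copies of the shrinking sphere joined by catenoidal necks. Most of the necks lie along parallel circles, and we tune these rows close to a resonance which traps the remaining necks in a prescribed pattern. The proof does not use a computer.
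\end{abstract}

\maketitle

\section{Introduction}

A surface $M\subset\R^3$ is a \emph{self-shrinker} if $H=\frac12\langle X,n\rangle$, or equivalently if it is minimal for the metric $e^{-|X|^2/4}\delta$. Its dilates $\sqrt{-t}\,M$ then move by mean curvature, and such solutions describe the singularities of the flow \cite{Hu}. The equation is invariant under $O(3)$. This paper asks how much of that symmetry a closed embedded solution has to keep.

In genus zero it keeps all of it, by Brendle's theorem \cite{Br}. In genus one there is Angenent's torus of revolution \cite{An}, and Palasek \cite{Pa} recently showed, with computer assistance, that rotational symmetry can fail: his torus has a symmetry group of order $12$. All embedded shrinkers known to us have a nontrivial symmetry, and the closed ones have a mirror plane. We show that in high genus no symmetry is forced at all.

\subsection{The main result}

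Let $\Sym(M)$ be the group of isometries of $\R^3$ which preserve $M$.

\begin{theorem}\label{thm:main}
For every sufficiently large $g$ there is a closed connected embedded self-shrinker $M\subset\R^3$ of genus $g$ with $\Sym(M)=\{\mathrm{id}\}$.
\end{theorem}

In particular, mean curvature flow of closed embedded surfaces has chiral singularity models: no rotation carries $M$ to its mirror image. The construction also allows us to prescribe the group.

\begin{theorem}\label{thm:groups}
Let $\Gamma\subset O(3)$ be a finite group which preserves a line. Then there are closed connected embedded self-shrinkers $M\subset\R^3$ of arbitrarily large genus with $\Sym(M)=\Gamma$.
\end{theorem}

Up to conjugacy, this covers every finite subgroup of $O(3)$ except the seven of tetrahedral, octahedral, and icosahedral type, which we do not treat. If $\Sym(M)$ is infinite, then $M$ is a surface of revolution, hence the sphere or a torus \cite{KM}, and Duan \cite{Du} has recently shown that the torus is Angenent's. Thus the polyhedral groups are the only ones left undecided. We give no explicit bound for the genus in Theorem~\ref{thm:main}.

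\subsection{Relation to previous work}

Closed embedded shrinkers of high genus were constructed by M{\o}ller \cite{Mo} and by Kapouleas and McGrath \cite{KMc}. For other examples, noncompact or not known to be compact, see \cite{KKM,Ng,Ke,BNS}. Each of these constructions, like that of \cite{Pa}, takes place in a symmetry class. Embedded minimal surfaces without symmetry were found in $\R^3$ by Traizet \cite{Tr}, and in the unit ball, with free boundary, by Platt, Schulz, and Wood \cite{PSW}.

Our surfaces are doublings in the sense of Kapouleas and Yang \cite{KY}. We use Kapouleas's linearized doubling \cite{Ka}, and the profiles of \S\ref{sec:profiles} are balanced rotationally invariant solutions of the kind studied in \cite{Ka,KMc}. That the matching conditions are the gradient of a Coulomb-type energy was observed by Chu and Stern \cite{CS}. The gluing theorems of \cite{KMc,CS} need a nondegeneracy in the positions of the necks which we do not have, so we prove a variational version, Proposition~\ref{prop:glue}. The idea of seeking asymmetric equilibria by placing extra particles at stagnation points of a symmetric one appears in the numerical work of Aref and Vainchtein on point vortices \cite{AV}. The resonance mechanism of \S\ref{sec:rot} and \S\ref{sec:discrete} is, to our knowledge, new.

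\subsection{Strategy of the proofs}

We join two copies of the sphere of radius $2$ by $N$ necks whose size is exponentially small in $N$. The shrinker equation reduces to finding a critical point of a function of the positions of the necks, which agrees with an explicit energy up to exponentially small errors. We can therefore afford to lose any power of $N$.

We place almost all the necks on three or four parallel circles. In the continuum limit, the linearized equations at angular frequency $n$ become $(T+n^2)\psi=0$ for a Schr\"odinger operator $T$ on the line. As the inner rows are thinned out, the lowest eigenvalue $-\kappa^2$ of $T$ tends to $-\infty$, so $\kappa$ passes through every large integer $k$.

We then add a few extra necks on two circles between the rows. They deform the rows, and thereby interact with each other. When $\kappa$ is slightly larger than $k$, the interaction is dominated by
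\[
\frac{c}{\kappa^2-k^2}\Big|\sum_l\pm e^{ik\theta_l}\Big|^2,\qquad c>0,
\]
where the $\theta_l$ are their longitudes. This locks them into $k$ equally spaced positions on each circle, and we may choose which positions to occupy. Three necks at the longitudes $0$, $2\pi/k$, $6\pi/k$ on one circle destroy every symmetry.

\subsection{Organization}

\S\ref{sec:glue} contains the gluing argument. \S\ref{sec:rot} studies the continuum limit and \S\ref{sec:discrete} the discrete rows. The theorems are proved in \S\ref{sec:geometry}.

\section{Reduction to finite dimensions}\label{sec:glue}

\subsection{Conventions}

Write $X=2e^zp$ with $p$ in the unit sphere $S^2$. Then $e^{-|X|^2/4}\delta$ is a constant multiple of
\[
\hat g=W(z)(g_{S^2}+dz^2),\qquad W(z)=\exp(1+2z-e^{2z})=1-2z^2+O(z^3),
\]
so we seek minimal surfaces in $(S^2\times\R,\hat g)$. The Jacobi operator $\Delta+4$ of the slice $z=0$ is invertible. Define $G$ by $(\Delta+4)G(\cdot,p)=2\pi\delta_p$. This is a Legendre function of the distance, of the form
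\begin{equation}\label{eq:G}
G(p,p')=J(|p-p'|^2)\log|p-p'|+J_1(|p-p'|^2)
\end{equation}
with $J,J_1$ smooth and $J(0)=1$. Put $R=J_1(0)$. For distinct points $p=(p_1,\dots,p_N)$ and positive numbers $\tau=(\tau_1,\dots,\tau_N)$, define a function $\Phi$ and a symmetric matrix $\M$ by
\[
\Phi=\sum_j\tau_jG(\cdot,p_j),\qquad \M_{jj'}=G(p_j,p_{j'})\ \ (j\neq j'),\qquad \M_{jj}=R+\log(\tau_j/2).
\]

Fix $K\geq1$, let $\eps>0$ be small, and put $L=|\log\eps|$. We call $(p,\tau)$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $N<L^K$, $|p_j-p_{j'}|>L^{-K}$ for $j\neq j'$, and $L^{-K}<\tau_j/\eps<L^K$;
\item[(A2)] $\M\tau=0$ and $\|(\M+I)^{-1}\|<L^K$;
\item[(A3)] $\Phi>\eps L^{-K}$ at all points at distance at least $\sqrt\eps/2$ from the $p_j$.
\end{itemize}
We write $a\lesssim b$, or $a=\tO(b)$, if $|a|\leq L^Cb$ with $C=C(K)$.

The $\tau$-derivative of $\M\tau$ is $\M+I$. Hence the admissible pairs form a manifold $\mathcal C$ with local coordinates $p$, and $|\nabla\tau|\lesssim\eps$. Differentiating $\M\tau=0$ and pairing with $\tau$ gives
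\begin{equation}\label{eq:gradP}
\nabla_{p_j}\sum_{j'}\tau_{j'}^2=-4\tau_jF_j,\qquad F_j=\sum_{j'\neq j}\tau_{j'}\nabla G(\cdot,p_{j'})(p_j).
\end{equation}

\begin{proposition}\label{prop:glue}
If $\eps$ is small in terms of $K$, there is a smooth function $\mathcal F$ on $\mathcal C$, invariant under $O(3)$ and under relabeling, with the following properties.
\begin{enumerate}
\item $|\nabla(\mathcal F+\pi\sum_j\tau_j^2)|\lesssim\eps^{5/2}$.
\item Each critical point $(p,\tau)$ of $\mathcal F$ determines a closed connected embedded self-shrinker $M$ of genus $N-1$. It is invariant under each element of $O(3)$ which preserves $(p,\tau)$ up to relabeling. The set $\{\langle X,n\rangle=0\}\subset M$ consists of $N$ disjoint closed curves, the $j$-th of which lies within $\tO(\eps)$ of $2p_j$.
\end{enumerate}
\end{proposition}

We call these curves the \emph{waists} of $M$.

\subsection{The initial surface}

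Let $x\in\R^2=\mathbb C$ be a stereographic coordinate centered at $p_j$ with $g_{S^2}=(1+|x|^2/4)^{-2}|dx|^2$, and put $\delta=L^{-K}/10$. For $|x|\leq2\delta$, the equation $\M\tau=0$ gives
\begin{equation}\label{eq:Phi}
\Phi=\tau_j\log(2|x|/\tau_j)+F_j\cdot x+\tO\big(\eps|x|^2\big|\log|x|\big|\big),\qquad |F_j|\lesssim\eps,
\end{equation}
and this expansion may be differentiated. Fix a smooth cutoff $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write $\zeta_a=\zeta(|x|/a)$.

Remove the discs $|x|<\tau_j/2$ from $S^2$ and glue two copies of the result, labeled $\pm$, along the boundary. We obtain a surface $S$ of genus $N-1$. Near the $j$-th seam it has coordinates $(t,\theta)$, where $x=\frac12\tau_je^{|t|+i\theta}$ and the sign of $t$ is that of the copy. Let $\rho=\zeta_\delta|x|(1+|x|^2/4)^{-1}+(1-\zeta_\delta)\delta$ near the $p_j$, and $\rho=\delta$ elsewhere. The metric $\chi=\rho^{-2}g_{S^2}$ equals $dt^2+d\theta^2$ for $|x|\leq\delta$. It has uniformly bounded geometry and area $\tO(1)$. We write $\|\cdot\|_k$ for the $C^{k,1/2}$ norm of $\chi$.

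Define a map $Y\colon S\to S^2\times\R$ and a transverse vector field $\mathbf e$ as follows. Outside the discs $|x|<2\sqrt\eps$, let $Y$ be the graph of $\pm\Phi$ and let $\mathbf e=\pm\partial_z$. For $|x|\leq\sqrt\eps$, in the ambient coordinates $(x,z)$, let
\[
Y=(\tau_j\cosh t\,e^{i\theta},\ \tau_jt),\qquad \mathbf e=(-\sech t\,e^{i\theta},\ \tanh t).
\]
These are a catenoid and its Euclidean unit normal. In between, interpolate linearly using $\zeta_{\sqrt\eps}$. By \eqref{eq:Phi}, the two formulas for $Y$ differ there by $\tO(\eps^{3/2})$, and those for $\mathbf e$ by $\tO(\eps^{1/2})$, together with their $\chi$-derivatives.

Put $Y_u=Y+u\mathbf e$. Define $E(u)$ by the requirement that the derivative of the $\hat g$-area of $Y_u$ in the direction $\dot u$ be $-\int E(u)\dot u\,dA_\chi$. Thus $E(u)=0$ exactly when $Y_u$ is minimal. Let
\[
\mathcal L=\Delta_\chi+4\rho^2+2\zeta_{\sqrt\eps}\sech^2t .
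\]

\begin{lem}\label{lem:E}
As operators from $C^{2,1/2}$ to $C^{0,1/2}$, and for $\|u\|_2\leq\eps^{5/4}$,
\[
\|E(0)\|_0\lesssim\eps^{3/2},\qquad \|DE(0)-\mathcal L\|\lesssim\eps^{1/2},\qquad \|DE(u)-DE(0)\|\lesssim\eps^{-1}\|u\|_2 .
\]
\end{lem}

\begin{proof}
Near each point, dilate the ambient coordinates by $1/\rho$. The surface then has bounded geometry, and $E(u)=\rho\widetilde E(u/\rho)$ for a quasilinear operator $\widetilde E$ with uniformly smooth coefficients. Since $\rho\gtrsim\eps$, the third estimate follows.

Where $|x|\leq2\sqrt\eps$, we have $|z|\lesssim\eps$, so the dilated metric is Euclidean up to $\tO(\eps)$. The dilated surface is a catenoid up to $\tO(\eps)$, and $\mathbf e$ is its normal up to $\tO(\eps^{1/2})$. The catenoid is minimal, with Jacobi operator $\partial_t^2+\partial_\theta^2+2\sech^2t$ in these coordinates. Since $\rho\lesssim\eps^{1/2}$, the first two estimates follow in this region.

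Elsewhere the area density of the graph of $\pm U$ is $W(\pm U)(1+|\nabla U|^2)^{1/2}$, whose quadratic part is $\frac12|\nabla U|^2-2U^2$. We have $(\Delta+4)\Phi=0$, $|\nabla^k\Phi|\lesssim\eps\rho^{-k}$, and $\rho\gtrsim\eps^{1/2}$. Hence $E(0)=\tO(\eps^2+\eps^3\rho^{-2})$ and $DE(0)=\rho^2(\Delta+4)+\tO(\eps)$.
\end{proof}

\subsection{The linear problem}

Fix a smooth $\omega\geq0$ supported in $[-1,1]$ with $\pi\int\omega\sech t\,dt=1$. Let $\omega_j$ be the $\R^2$-valued function $\omega(t)(\cos\theta,\sin\theta)$ on the $j$-th neck.

\begin{lem}\label{lem:linear}
For every $f\in C^{0,1/2}(S)$ there are unique $u\in C^{2,1/2}(S)$ and $c\in(\R^2)^N$ with
\[
\mathcal Lu=f+\sum_jc_j\cdot\omega_j,\qquad \int u\,\omega_j\,dA_\chi=0\ \text{ for all }j.
\]
They satisfy $\|u\|_2+|c|\lesssim\|f\|_0$.
\end{lem}

\begin{proof}
The problem is Fredholm of index zero. It therefore suffices to construct a solution, linear in $f$ and obeying the bound, with an error of norm $\tO(\eps^{1/4})\|f\|_0$. Let $\|f\|_0=1$.

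On the infinite cylinder, we first solve
\[
(\partial_t^2+\partial_\theta^2+2\sech^2t)u_j=\zeta_{\sqrt\eps}f+c_j\cdot\omega_j,\qquad \int u_j\,\omega_j=0.
\]
The operator $-\partial_t^2-2\sech^2t$ has spectrum $\{-1\}\cup[0,\infty)$, with ground state $\sech t$. So on functions with zero mean in $\theta$, our operator has a spectral gap and the kernel $\sech t\,e^{\pm i\theta}$. We choose $c_j$ to make the right side orthogonal to this kernel, solve in $L^2$, and add an element of the kernel. This part of $u_j$ is $\tO(1)$ and, by separation of variables, decays like $e^{-|t|}$ beyond the support of the right side. The mean in $\theta$ is found by variation of constants from the homogeneous solutions $\tanh t$ and $t\tanh t-1$, and we may add any combination $\alpha_j\tanh t+\gamma_j(t\tanh t-1)$ of them. If $\alpha_j,\gamma_j=\tO(1)$, then for $|x|\sim\eps^{1/4}$ we get
\begin{equation}\label{eq:inner}
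u_j=(A_j^\pm\pm\alpha_j-\gamma_j)+(B_j^\pm+\gamma_j)|t|+\tO(\eps^{1/4}),
\end{equation}
where $A_j^\pm,B_j^\pm=\tO(1)$ depend only on $f$.

On the two spheres, solve $(\Delta+4)v_0^\pm=\rho^{-2}(1-\zeta_{\sqrt\eps})f$. The Green representation gives $v_0^\pm=\tO(1)$, and $v_0^\pm$ solves the homogeneous equation for $|x|<\sqrt\eps$. Put $v^\pm=v_0^\pm+\sum_jb_j^\pm G(\cdot,p_j)$. If $b^\pm=\tO(1)$, then for $|x|\sim\eps^{3/4}$,
\begin{equation}\label{eq:outer}
v^\pm=v_0^\pm(p_j)+(\M b^\pm)_j+b_j^\pm|t|+\tO(\eps^{1/4}).
\end{equation}

We make the affine parts of \eqref{eq:inner} and \eqref{eq:outer} agree. The slopes give $b^\pm=B^\pm+\gamma$. The sum of the two equations for the constant terms then prescribes $(\M+I)\gamma$, and their difference prescribes $\alpha$. By (A2) there is a solution of size $\tO(1)$. Let $\ell$ be the common affine function on a half-cylinder, and set
\[
u=\ell+\zeta_{\eps^{1/4}}(u_j-\ell)+(1-\zeta_{\eps^{3/4}})(v^\pm-\ell)
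\]
there, and $u=v^\pm$ away from the necks. The errors from differentiating the cutoffs are $\tO(\eps^{1/4})$ by \eqref{eq:inner}, \eqref{eq:outer}, and Schauder estimates. The other errors come from $\sech^2t$ on $|x|\geq\eps^{3/4}$ and from $\rho^2$ on $|x|\leq2\eps^{1/4}$, and both are $\tO(\eps^{1/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:glue}}

By Lemmas~\ref{lem:E} and~\ref{lem:linear} and the contraction principle, there is a unique $(u,c)$ of norm at most $\eps^{5/4}$ with
\begin{equation}\label{eq:projected}
E(u)=\sum_jc_j\cdot\omega_j,\qquad \int u\,\omega_j\,dA_\chi=0,
\end{equation}
and $\|u\|_2+|c|\lesssim\eps^{3/2}$. Let $\mathcal F(p,\tau)$ be the area of $Y_u$. The construction commutes with $O(3)$ and with relabeling. We identify the surfaces $S$ for nearby parameters by a smooth family of diffeomorphisms which preserve $(t,\theta)$ for $|t|\leq2$. The implicit function theorem then shows that $u$ and $\mathcal F$ depend smoothly on the point of $\mathcal C$.

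For a vector field $V$ along $Y_u$, let $[V]$ be the coefficient of $\mathbf e$ when $V$ is split into a multiple of $\mathbf e$ and a tangent vector. By \eqref{eq:projected}, the first variation of area along $V$ is $-\sum_jc_j\cdot\int\omega_j[V]$. Consider a curve in $\mathcal C$ with velocity $\dot p$, and transport the frames at the $p_j$ in parallel. On the support of $\omega_j$, the variation field is $\dot p_j+\dot u\,\mathbf e+\tO(\eps|\dot p|)$, because $|\dot\tau|\lesssim\eps|\dot p|$. Here $\int\dot u\,\omega_j=0$, and $[\dot p_j]=-\sech t\ \dot p_j\cdot(\cos\theta,\sin\theta)+\tO(\eps^{1/2}|\dot p|)$. Therefore
\begin{equation}\label{eq:gradF}
\nabla\mathcal F=\big(I+\tO(\eps^{1/2})\big)c .
\end{equation}

To compute $c_j$, take a unit vector $e\in T_{p_j}S^2$ and the Killing field $Z$ of $S^2$ with $Z(p_j)=e$ and $\nabla Z(p_j)=0$. As above, the first variation along $\zeta_\delta Z$ is $c_j\cdot e+\tO(\eps^{1/2}|c|)$. Since $Z$ is Killing for $\hat g$, this variation is an integral over the two annuli $\delta\leq|x|\leq2\delta$. There the surface consists of graphs of $\pm\Phi+\tO(\eps^{3/2})$. Expanding the area density, and using $\int\operatorname{div}(\zeta_\delta Z)=0$, we find that the variation equals
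\[
2\int\langle\mathsf S,\nabla(\zeta_\delta Z)\rangle+\tO(\eps^{5/2}),\qquad \mathsf S=\big(\tfrac12|\nabla\Phi|^2-2\Phi^2\big)g_{S^2}-d\Phi\otimes d\Phi .
\]
The tensor $\mathsf S$ is divergence free away from the singularities. Integrating by parts down to a small circle about $p_j$ and using \eqref{eq:Phi}, we see that the integral is $2\pi\tau_jF_j\cdot e$. Hence $c_j=4\pi\tau_jF_j+\tO(\eps^{5/2})$. With \eqref{eq:gradF} and \eqref{eq:gradP}, this proves (1).

At a critical point $c=0$ by \eqref{eq:gradF}, so $Y_u$ is minimal, and it is smooth by elliptic regularity. After dilation by $1/\tau_j$, the part $|t|\leq2$ of a neck is $C^2$-close to a catenoid. So it is embedded, and $\partial_z$ is tangent to it along exactly one closed curve. Outside the regions $|t|<1$, the surface consists of two graphs over domains in $S^2$. These lie in $\{z>0\}$ and $\{z<0\}$, by \eqref{eq:Phi}, (A3), and $|u|\lesssim\eps^{3/2}$. Since $\partial_z$ is the radial direction in $\R^3$, this proves (2). \qed

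\section{Rotationally symmetric configurations}\label{sec:rot}

We use Mercator coordinates $w=s+i\theta$ on $S^2$, in which
\[
\Delta+4=\cosh^2s\,(\partial_s^2+\partial_\theta^2+q),\qquad q=4\sech^2s .
\]
Let $\iota$ denote the reflection $s\mapsto-s$.

\subsection{Profiles}\label{sec:profiles}

A \emph{profile} is a bounded positive continuous function $\phi$ on $\R$, with corners $s_1<\dots<s_r$, such that
\begin{equation}\label{eq:profile}
\phi''+q\phi=0\ \text{ off the corners},\qquad \phi'(s_i\pm)=\pm\beta_i\phi(s_i),\quad\beta_i>0.
\end{equation}
Near either end of $\R$, a bounded solution is unique up to a factor and has $\phi'=O(e^{-2|s|})$. The function $u=\phi'/\phi$ solves $u'=-q-u^2<0$ off the corners. So $\phi$ has exactly one critical point between consecutive corners and no others. These are nondegenerate maxima, which we call \emph{ridges}.

\begin{lem}\label{lem:profiles}
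Let $r\in\{3,4\}$. For some $\beta_0>0$ there is a continuous family of even profiles with $r$ corners, indexed by $\beta\in(0,\beta_0]$, with $\beta_i=\beta$ for $1<i<r$. As $\beta\to0$, the inner corners tend to $0$ and $\phi$ tends to an even profile with two corners.
\end{lem}

\begin{proof}
Let $\phi_0$ be the solution of $\phi''+q\phi=0$ which tends to $1$ at $-\infty$. For the potentials $2\sech^2s$ and $6\sech^2s$, the corresponding solutions are $-\tanh s$ and $\frac12(3\tanh^2s-1)$. Their Pr\"ufer angles start from $\pi/2$ and equal $\pi$ and $3\pi/2$ at $s=0$. By Sturm comparison, the angle of $\phi_0$ at $0$ lies in $(\pi,3\pi/2)$. Let $s_*<0$ be the first zero of $\phi_0$.

For $s_1<s_*$, follow $\phi_0$ up to $s_1$, reverse the sign of the derivative there, and continue. The angle at $0$ tends to a value in $(\pi,3\pi/2)$ as $s_1\to-\infty$, and to a value in $(0,\pi/2)$ as $s_1\to s_*$. So it equals $\pi/2$ for some $s_1$, and reflection gives an even profile with two corners. The derivative $\dot u$ of $u$ with respect to $s_1$ equals $2(q(s_1)+\beta_1^2)>0$ at $s_1+$, and $\phi^2\dot u$ is constant for $s>s_1$. Hence $\dot u(0)>0$.

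If $r=3$, put $s_2=0$. If $r=4$, let $s_2<0$ be the point where the solution of $u'=-q-u^2$, $u(0)=0$ takes the value $\beta$. For small $\beta$, the implicit function theorem gives $s_1$ such that $u(s_2-)=-\beta$. Insert a corner at $s_2$ and reflect.
\end{proof}

Let $\varsigma\colon\R\to\{\pm1\}$ change sign exactly at the corners. Let
\begin{equation}\label{eq:T}
T=-\partial_s^2-q-\sum_i\frac{2q(s_i)}{\beta_i}\delta_{s_i}
\end{equation}
be the operator on $L^2(\R)$ defined by the corresponding quadratic form on $H^1(\R)$. Its essential spectrum is $[0,\infty)$. Put $T_3=T$ when $r=3$, and let $T_4$ be the restriction of $T$ to even functions when $r=4$.

\begin{lem}\label{lem:spectrum}
After decreasing $\beta_0$, the following hold.
\begin{enumerate}
\item The lowest eigenvalue $-\kappa^2$ of $T_r$ is simple, with a positive even normalized eigenfunction $\psi_1$. It is continuous in $\beta$, and $\kappa\to\infty$ as $\beta\to0$.
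\item The rest of the spectrum of $T_r$ lies in $(-4,\infty)$.
\item The number $-1$ is a simple eigenvalue of $T_3$, and is not an eigenvalue of $T_4$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), only the limit needs comment, and it follows by testing with any fixed positive even function. Sturm's theory applies to $T$, so its eigenfunctions are alternately even and odd. By \eqref{eq:profile}, the function $\varsigma\phi'\cosh s$ is an eigenfunction with eigenvalue $-1$. Its zeros are the $r-1$ ridges, so $-1$ is the $r$-th eigenvalue of $T$. This gives (3).

By the min--max principle, the $(r-1)$-th eigenvalue of $T$ is at least the bottom of the spectrum with Dirichlet conditions at the $r-2$ inner corners. As $\beta\to0$, this bound tends to the lowest Dirichlet eigenvalue on $(0,\infty)$ for the profile with two corners. That eigenvalue is $-1$, since $|\phi'|\cosh s$ is a positive eigenfunction. Finally, when $r=4$ the second eigenfunction of $T$ is odd. This gives (2).
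\end{proof}

\subsection{The continuum energy}

Fix a profile from Lemma~\ref{lem:profiles}, and put $a_i=\phi(s_i)$ and $A=\sum_i2\beta_ia_i^2$. Consider curves $w_i(\theta)=s_i+i\theta+\xi_i(\theta)$, where $\xi=\xi^s+i\xi^\theta$, with weights $a_i+\alpha_i(\theta)$, and a number $\lambda=1+\lambda'$. Define
\begin{gather*}
\mu=\sum_i2\beta_i\,(w_i)_*\Big((a_i+\alpha_i)\frac{d\theta}{2\pi}\Big),\qquad U=\int G(\cdot,p)\,d\mu(p),\\
\Psi_\infty=\int U\,d\mu-\lambda\Big(\sum_i2\beta_i\int(a_i+\alpha_i)^2\frac{d\theta}{2\pi}-A\Big).
\end{gather*}
Write $[\,\cdot\,]$ for the jump across a curve and $\langle\,\cdot\,\rangle$ for the mean of the two one-sided limits. By the classical jump relations for a single layer potential, the Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
U=\lambda(a_i+\alpha_i)\quad\text{and}\quad\langle\nabla U\rangle=0\quad\text{on the $i$-th curve},
\end{equation}
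together with the constraint multiplying $\lambda$. At $v=(\xi,\alpha,\lambda')=0$ we have $U=\phi$, so this is a critical point.

The Hessian there splits into Hermitian forms $\mathcal H_n$ on the variations proportional to $e^{in\theta}$. In $\mathcal H_0$ we include $\lambda'$ and omit $\xi^\theta$, which only rotates the circles.

We also need the response to an external measure $\mu'=\sum_la_l\delta_{(s_l,\theta_l)}$ supported off the circles. It adds $2\int U\,d\mu'$ to the energy. Let $\ell_n$ be the part of frequency $n$ of the derivative of this term. When $\mathcal H_n$ is nondegenerate, put $I_n=-\frac12\langle\mathcal H_n^{-1}\ell_n,\ell_n\rangle$.

\begin{lem}\label{lem:continuum}
\begin{enumerate}
\item The form $\mathcal H_0$ is nondegenerate. So is the restriction of every $\mathcal H_n$ to $\{\xi=0\}$.
\item For $n\neq0$, the kernel of $\mathcal H_n$ is isomorphic to that of $T+n^2$. For $n=\pm1$ it is spanned by a vector with $\xi_i^s=\cosh s_i$.
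\item If $n\neq0$ and $T+n^2$ is invertible, then
\[
I_n=-\big\langle(T+n^2)^{-1}z_n,z_n\big\rangle+O(1),\qquad z_n=\sum_l\varsigma(s_l)a_le^{-in\theta_l}\delta_{s_l},
\]
where the term $O(1)$ depends only on $n$ and $\mu'$.
\end{enumerate}
When $r=4$, these statements also hold for $\iota$-invariant variations and measures with $T_4$ in place of $T$, except that the kernel for $n=\pm1$ is then trivial.
\end{lem}

\begin{proof}
Let $V(s)e^{in\theta}$ be the first variation of $U$ off the circles. It is bounded and solves $V''+(q-n^2)V=0$. The continuity of $U$ and the jump of its normal derivative give, at $s_i$,
\begin{equation}\label{eq:jumps}
[V]=-2\beta_ia_i\xi^s,\qquad [V']=2\beta_i(\alpha-ina_i\xi^\theta).
\end{equation}
These conditions determine $V$, because $\Delta+4$ is invertible. Since $\phi''=-q\phi$ on both sides of a corner, the linearization of \eqref{eq:EL} is
\begin{equation}\label{eq:linEL}
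\langle V\rangle=\alpha+\lambda'a_i,\qquad n\langle V\rangle=0,\qquad \langle V'\rangle=q(s_i)a_i\xi^s,
\end{equation}
where $\lambda'=0$ unless $n=0$.

Let $n=0$. The Wronskian $\phi V'-\phi'V$ is piecewise constant and vanishes near $\pm\infty$. By \eqref{eq:jumps} and the first equation in \eqref{eq:linEL}, its jump at $s_i$ is $-2\beta_ia_i^2\lambda'$. Hence $\lambda'=0$ and the Wronskian vanishes identically. By the third equation, its mean at $s_i$ is $a_i^2(q(s_i)+\beta_i^2)\xi^s$, so $\xi^s=0$. Then $V=c\phi$ and $\alpha_i=ca_i$, and the linearized constraint gives $c=0$.

On $\{\xi=0\}$ only the first equation in \eqref{eq:linEL} is imposed, and the same argument applies for $n=0$. For $n\neq0$ we obtain $(\phi^2(V/\phi)')'=n^2\phi V$ on all of $\R$. Multiplying by $\overline V/\phi$ and integrating gives $V=0$, and so $\alpha=0$. This proves (1).

For $n\neq0$, the first two equations in \eqref{eq:linEL} say that $\alpha=0$ and that $\psi=\varsigma V$ is continuous. Then
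\[
\psi(s_i)=-\varsigma(s_i+)\beta_ia_i\xi^s,\qquad [\psi']=2\varsigma(s_i+)\langle V'\rangle,
\]
so the third equation reads $[\psi']=-2q(s_i)\psi(s_i)/\beta_i$. Thus $(T+n^2)\psi=0$. Conversely, $\psi$ determines $\xi^s$ and $\xi^\theta$ through \eqref{eq:jumps}. This proves (2), the case $n=\pm1$ coming from $\psi=-\varsigma\phi'\cosh s$.

For (3), let $v=-\mathcal H_n^{-1}\ell_n$. Add to $V$ the mode $n$ of the potential of $\mu'$. The sum satisfies \eqref{eq:jumps} and \eqref{eq:linEL}, so the corresponding $\psi$ solves $(T+n^2)\psi=-z_n$. Now $I_n=\frac12\ell_n(v)$ is the integral against $\mu'$ of the original $Ve^{in\theta}$. It therefore equals $-\langle(T+n^2)^{-1}z_n,z_n\rangle$ minus the mode $n$ of the energy of $\mu'$ itself.

Finally, $\varsigma$ is even when $r=4$, so $\iota$-invariant variations correspond to even $\psi$.
\end{proof}

\section{Discrete rows}\label{sec:discrete}

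\subsection{Choice of the parameters}\label{sec:choice}

Let $\Gamma$ be as in Theorem~\ref{thm:groups}, possibly trivial. We may assume that it preserves the polar axis, so that it acts by maps $(s,\theta)\mapsto(\pm s,\pm\theta+c)$. Take $r=4$ if $\iota\in\Gamma$, and $r=3$ otherwise.

The function $(\sgn s)^r$ transforms by a character of $\Gamma$. By the choice of $r$, this character descends to the image of $\Gamma$ in $O(2)$, which is cyclic or dihedral. Every real character of such a group is realized by a translate of $\cos k\theta$ for infinitely many $k$. So, after conjugating $\Gamma$ by a rotation about the axis, we may fix an integer $k>\max(100|\Gamma|,\kappa(\beta_0))$ such that
\begin{equation}\label{eq:pattern}
(\sgn s)^r\cos k\theta\quad\text{is $\Gamma$-invariant.}
\end{equation}
Let $\beta_*>0$ be the smallest $\beta$ with $\kappa(\beta)=k$. We always take $\beta<\beta_*$ close to $\beta_*$, so that $k<\kappa<k+1$.

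Let $\pm\bar s$ be the two outermost ridges, with $\bar s>0$, and put $h=2\pi/k$. Choose $\theta_*\in h\Z$ and define
\[
\mathsf C=\{(\bar s,\theta_*),\ (\bar s,\theta_*+h),\ (\bar s,\theta_*+3h)\},\qquad \mathsf Y=\bigcup_{\gamma\in\Gamma}\gamma\mathsf C=\{(s_l^0,\theta_l^0)\}.
\]
We call the sets $\gamma\mathsf C$ \emph{clusters}. The subgroup of $\Gamma$ which preserves the upper ridge acts faithfully on it, and has a free orbit of equally spaced points. We take $\theta_*$ within $h$ of such a point. Then clusters with different $\gamma$ on the same ridge are more than $10h$ apart in longitude. Since $\varsigma(-\bar s)=(-1)^r\varsigma(\bar s)$, it follows from \eqref{eq:pattern} that
\begin{equation}\label{eq:phase}
\varsigma(s_l^0)e^{ik\theta_l^0}\quad\text{is independent of }l.
\end{equation}

Let $m$ be a large real number, and let $m_1,\dots,m_r$ be integers with $|m_i-2\beta_im|\leq2k$. If $\Gamma$ is nontrivial, we also require $m_i=m_{r+1-i}\in2k\Z$. The $i$-th \emph{row} consists of the $m_i$ points $(s_i,2\pi j/m_i)$, and the points of $\mathsf Y$ are the \emph{extra necks}. Together they form a $\Gamma$-invariant set of $N=\sum_im_i+3|\Gamma|$ points. Thus $\Gamma$ permutes the labels, and it acts on labeled configurations by the isometry followed by the relabeling.

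Constants may depend on $\Gamma$, $k$, and $\beta$, but not on $m$. We call a bound \emph{uniform} if it is also independent of $\beta$ near $\beta_*$.

\subsection{The discrete energy}

For positions $p_j$, weights $a_j>0$, and $\lambda\in\R$, let
\begin{equation}\label{eq:Psi}
\Psi=\frac1{m^2}\Big(\sum_{j\neq j'}a_ja_{j'}G(p_j,p_{j'})+\sum_ja_j^2\big(\log a_j+R-\tfrac12\big)\Big)-\lambda\Big(\frac1m\sum_ja_j^2-A\Big).
\end{equation}
Put $\tau_j=2e^{-m\lambda}a_j$. Then $\Psi$ is critical in $(a,\lambda)$ exactly when $\M\tau=0$ and $\sum_ja_j^2=mA$. In that case
\begin{equation}\label{eq:critvalue}
\Psi=A\Big(\lambda-\frac1{2m}\Big)=\text{const}-\frac A{2m}\log\sum_j\tau_j^2 .
\end{equation}

We divide the variables into two groups. The \emph{slow variables} $b$ are a phase $\vartheta_i\in\R/2\pi\Z$ for each row, and the positions $(s_l,\theta_l)$ of the extra necks, subject to
\begin{equation}\label{eq:box}
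|s_l-s_l^0|\leq m^{-1/4},\qquad |\theta_l-\theta_l^0|\leq h/10,\qquad \sum_l(\theta_l-\theta_l^0)=0.
\end{equation}
Let $b_0$ be the point given by $\vartheta=0$ and $\mathsf Y$. Let $B$ be the component of $b_0$ in the set of $\Gamma$-invariant $b$. It is the product of a torus, possibly a point, and a convex polytope.

The \emph{fast variables} are $v=(\xi,\alpha,\lambda')$, where $\lambda=1+\lambda'$. The $j$-th neck of the $i$-th row has position $s_i+i\theta_j+\xi_j$, with $\theta_j=\vartheta_i+2\pi j/m_i$, and weight $\phi(s_i)+\alpha_j$. The $l$-th extra neck has weight $\phi(s_l)+\alpha_l$. Let $\mathcal X$ be the space of those $v$ for which $\xi^\theta$ has mean zero on each row, and which also satisfy the following condition:
\begin{itemize}
\item if $r=3$, then $\xi^s$ has no Fourier modes $\pm1$ on the middle row;
\item if $r=4$, then $v$ is $\iota$-invariant.
\end{itemize}
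Let $\mathcal X_a$ be the space of all $v$ with $\xi=0$, with no symmetry imposed.

For two necks in the same row, put $d_{jj'}=2|\sin\frac12(\theta_j-\theta_{j'})|$ and $D\xi_{jj'}=(\xi_j-\xi_{j'})/d_{jj'}$. We use the norms
\begin{align*}
\|v\|^2&=m^{-2}\sum|D\xi_{jj'}|^2+m^{-1}\sum|\xi_j|^2+m^{-1}\sum\alpha_j^2+\lambda'^2,\\
\|v\|_*&=\max|D\xi_{jj'}|+\max|\xi_j|+\max|\alpha_j|+|\lambda'|,
\end{align*}
where the terms with $\alpha$ include the extra necks. Clearly $\|v\|_*\leq Cm\|v\|$. On the $i$-th row, we expand $\xi^s$, $\xi^\theta$, and $\alpha$ in the functions $e^{in\theta_j}$, $-m_i/2<n\leq m_i/2$. The identity
\begin{equation}\label{eq:sines}
\sum_{j'\neq j}\frac{|e^{in\theta_j}-e^{in\theta_{j'}}|^2}{d_{jj'}^2}=|n|(m_i-|n|)
\end{equation}
shows that the contribution of a row to $\|v\|^2$ is comparable to $\sum_n(1+|n|)(|\hat\xi^s_n|^2+|\hat\xi^\theta_n|^2)+|\hat\alpha_n|^2$.

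By \eqref{eq:G}, for $s$ and $s'$ in a bounded set,
\begin{equation}\label{eq:split}
G=\log\big|2\sinh\tfrac12(w-w')\big|+G_1(w,w').
\end{equation}
At distance $d$ we have $|G_1|+|\nabla G_1|\leq C$, $|\nabla^2G_1|\leq C(1+|\log d|)$, and $|\nabla^3G_1|\leq C/d$.

\begin{lem}\label{lem:third}
If $\|v\|_*$ is smaller than a fixed constant, the third derivative of $\Psi$ in the fast variables satisfies
\[
|D^3\Psi(b,v)[v_1,v_2,v_3]|\leq C\log m\,\|v_1\|_*\|v_2\|\,\|v_3\| .
\]
\end{lem}

\begin{proof}
Distances within a row remain comparable to $d_{jj'}$. For a pair in one row, the logarithm in \eqref{eq:split} gives products of three factors, one from each $v_i$, each bounded by $C(|D\xi_{jj'}|+|\alpha_j|+|\alpha_{j'}|)$. The function $G_1$ gives $C/d_{jj'}$ times products of three factors $|\xi_j|+|\xi_{j'}|+|\alpha_j|+|\alpha_{j'}|$. All other pairs are a fixed distance apart, and give such products with a bounded coefficient. We bound the factor from $v_1$ by $\|v_1\|_*$, and apply the Cauchy--Schwarz inequality and $m^{-1}\sum_{j'}d_{jj'}^{-1}\leq C\log m$. The two remaining sums in \eqref{eq:Psi} are treated in the same way.
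\end{proof}

\begin{lem}\label{lem:hessian}
The Hessian $H$ of $\Psi(b,\cdot)$ at $v=0$ satisfies $\|H-H^0\|\leq Cm^{-1/2}$. Here $H^0$ is the direct sum of $-2m^{-1}\sum_l\alpha_l^2$ and of Hermitian forms $H_n$, one for each frequency $n$, which do not depend on $b$. They have the following properties.
\begin{enumerate}
\item For each $n$, we have $H_n\to\mathcal H_n$ as $m\to\infty$.
\item For large $m$, the form $H^0$ is bounded and has bounded inverse, both on $\mathcal X$ and on $\mathcal X_a$. The bounds for the blocks with $n\neq\pm k$ are uniform.
\end{enumerate}
\end{lem}

\begin{proof}
Apart from $-2m^{-1}\sum_l\alpha_l^2$, the terms involving extra necks have norm $O(m^{-1/2})$, since $|\alpha_l|\leq\sqrt m\|v\|$. The interaction within a row is invariant under cyclic shifts, so it is diagonal in $n$. Different rows interact through smooth kernels depending on $\theta-\theta'$. Up to an error smaller than any power of $m$, we may therefore replace the sums over the other row by integrals and discard the coupling between rows for $|n|>\sqrt m$. This defines $H_n$. Its entries are Riemann sums of functions with at most logarithmic singularities, and (1) follows.

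Consider large $|n|$. The second derivative of the logarithm in \eqref{eq:split} along a row is $(D\xi^s)^2-(D\xi^\theta)^2$. By \eqref{eq:sines}, the $i$-th row therefore contributes to $H_n$ the diagonal form
\[
\phi(s_i)^2\,\frac{m_i|n|(m_i-|n|)}{m^2}\big(|\hat\xi^s_n|^2-|\hat\xi_n^\theta|^2\big)-\frac{2m_i}m|\hat\alpha_n|^2 .
\]
This form is uniformly bounded and invertible with respect to $\|\cdot\|$. The other terms are as follows.
\begin{itemize}
\item The $\xi\xi$ entries are $O(1)$, by the bound for $\nabla^2G_1$.
\item The $\xi\alpha$ entries are $O(\log|n|)$, since $m^{-1}\sum_{j'}|e^{in\theta_j}-e^{in\theta_{j'}}|/d_{jj'}\leq C\log|n|$.
\item The $\alpha\alpha$ entries are $O(1/m)$ plus discrete Fourier coefficients of $G$. These tend to zero as $|n|,m\to\infty$, because $G$ is the sum of a smooth function and one with arbitrarily small discrete $L^1$ norm.
\end{itemize}
Relative to $\|\cdot\|$, all three tend to zero. So (2) holds for $|n|\geq n_0$, with $n_0$ uniform.

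For $|n|<n_0$ we use (1) and Lemmas~\ref{lem:spectrum} and~\ref{lem:continuum}. The forms $\mathcal H_n$ are nondegenerate on $\mathcal X_a$. They are nondegenerate on $\mathcal X$ because $k<\kappa<k+1$. For $r=3$ and $n=\pm1$, note that $\mathcal X$ meets the block in a complement of the kernel. If $n\neq\pm k$, nondegeneracy holds at $\beta=\beta_*$ as well, which gives uniformity.
\end{proof}

\subsection{The reduced energy}

\begin{proposition}\label{prop:reduced}
Let $m$ be large in terms of $\beta$. For every $b\in B$, the function $\Psi(b,\cdot)$ has a unique critical point $v(b)$ on $\{v\in\mathcal X:\|v\|_*\leq m^{-1/5}\}$. It is $\Gamma$-invariant and smooth in $b$, and $\|v(b)\|\leq Cm^{-1}\log m$. The Hessian at $v(b)$ has bounded inverse on $\mathcal X$ and on $\mathcal X_a$. Moreover,
\begin{equation}\label{eq:reduced}
\Psi(b,v(b))=c_m+\frac1m\sum_l\phi(s_l)^2+\frac1{m^2}\Big(\frac{2\phi(\bar s)^2\psi_1(\bar s)^2}{\kappa^2-k^2}\Big|\sum_le^{ik(\theta_l-\theta_l^0)}\Big|^2+O(1)\Big),
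\end{equation}
where $c_m$ is independent of $b$ and the bound $O(1)$ is uniform.
\end{proposition}

\begin{proof}
The derivative of $\Psi(b,\cdot)$ at $0$ has three parts.

The rows alone contribute the errors in the Riemann sums for \eqref{eq:EL}. Up to terms smaller than any power of $m$, these are constant along each row and independent of $b$. They give a linear form $\ell^0$ of frequency zero and norm $O(m^{-1}\log m)$.

The extra necks exert on the rows and on $\lambda$ a force $\ell'$ which is $1/m$ times a sampled smooth function. Its Fourier coefficients are $O(m^{-1}(1+|n|)^{-\nu})$ for every $\nu$, uniformly. For $n\neq0$, $m\ell_n'-\ell_n\to0$, where $\ell_n$ is the form of Lemma~\ref{lem:continuum} for the weights $a_l=\phi(s_l)$.

Finally, the derivatives in the $\alpha_l$ are $O(m^{-2})$, by the choice of these weights. They give a form of norm $O(m^{-3/2})$.

Let $v_1=-(H^0)^{-1}(\ell^0+\ell')\in\mathcal X$. Since $H^0$ is block diagonal, the coefficients of $v_1$ decay rapidly, and $\|v_1\|+\|v_1\|_*\leq Cm^{-1}\log m$. Lemmas~\ref{lem:third} and~\ref{lem:hessian} give $\|D\Psi(b,v_1)\|\leq Cm^{-3/2}\log m$. They also show that the Hessian is within $o(1)$ of $H^0$ on the convex set $\|v\|_*\leq m^{-1/5}$. This set contains the ball $\|v-v_1\|\leq m^{-5/4}$, on which $v\mapsto v-(H^0)^{-1}D\Psi(b,v)$ is a contraction into itself. We obtain existence, uniqueness, and the stated bounds. Invariance and smoothness follow from uniqueness. By Taylor's formula,
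\[
\Psi(b,v(b))=\Psi(b,0)-\tfrac12\big\langle(H^0)^{-1}(\ell^0+\ell'),\ell^0+\ell'\big\rangle+o(m^{-2}).
\]

We evaluate the terms. Up to a constant and a uniform $O(m^{-2})$, the value $\Psi(b,0)$ equals $m^{-1}\sum_l(2a_l\phi(s_l)-a_l^2)=m^{-1}\sum_l\phi(s_l)^2$. Up to negligible errors, the frequency zero part of the quadratic term depends only on the $s_l$. It has Lipschitz constant $O(m^{-2}\log m)$, so by \eqref{eq:box} it is constant up to $o(m^{-2})$. The frequencies $n\neq0,\pm k$ contribute a uniform $O(m^{-2})$, by Lemma~\ref{lem:hessian}.

The frequencies $\pm k$ contribute $m^{-2}(I_k+I_{-k}+o(1))$. The measures $z_{\pm k}$ are bounded in $H^{-1}(\R)$, and by Lemma~\ref{lem:spectrum} the only part of the spectrum of $T_r$ near $-k^2$ is $-\kappa^2$. So Lemma~\ref{lem:continuum}(3) gives, uniformly,
\[
I_k+I_{-k}=\frac2{\kappa^2-k^2}\Big|\sum_l\varsigma(s_l)\phi(s_l)\psi_1(s_l)e^{ik\theta_l}\Big|^2+O(1).
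\]
Now use that $\phi$ and $\psi_1$ are even, that $s_l-s_l^0\to0$, and \eqref{eq:phase}.
\end{proof}

Both explicit terms in \eqref{eq:reduced} are largest at $b_0$. If $|s_l-s_l^0|=m^{-1/4}$ for some $l$, the first drops by at least $cm^{-3/2}$, because ridges are nondegenerate maxima of $\phi$. If $|\theta_l-\theta_l^0|=h/10$ for some $l$, then by the last condition in \eqref{eq:box} the squared sum drops by a positive amount depending only on $k$ and $\Gamma$. Its coefficient tends to $+\infty$ as $\beta\to\beta_*$, while the error is uniform. We may therefore fix $\beta$, once and for all, so that for all large $m$
\begin{equation}\label{eq:margin}
\Psi(b_0,v(b_0))\geq\max_{b\in\partial B}\Psi(b,v(b))+m^{-2}.
\end{equation}

\section{Geometric conclusions}\label{sec:geometry}

\subsection{Admissibility}

Let $\xi(b)$ be the first component of $v(b)$. Let $\eta$ range over the $\Gamma$-invariant displacements $\xi$ allowed in $\mathcal X$, with the Euclidean norm. Let $p(b,\eta)$ be the configuration with slow variables $b$ and displacement $\xi(b)+\eta$.

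The derivatives of $\Psi$ of any fixed order are bounded by a power of $m$, and so are the inverses of the Hessians in Proposition~\ref{prop:reduced}. By the implicit function theorem there is $P=m^C$, with $C\geq3$, such that the following holds for $|\eta|\leq1/P$. The critical point of $\Psi$ in $(a,\lambda)$ continues smoothly and $\Gamma$-invariantly to $p(b,\eta)$, with polynomially bounded derivatives. The critical value $\mathcal E_0(b,\eta)$ has derivatives up to order three bounded by $P$, and
\[
\mathcal E_0(b,0)=\Psi(b,v(b)),\qquad \nabla_\eta\mathcal E_0(b,0)=0,\qquad \|\mathsf H(b)^{-1}\|\leq P,\qquad \mathsf H(b):=\nabla_\eta^2\mathcal E_0(b,0).
\]
For the last bound, note that $\mathsf H(b)$ is a Schur complement in the Hessian on $\mathcal X$, restricted to the $\Gamma$-invariant vectors. Enlarging $P$, we may assume that the spectral projections $\Pi_\pm(b)$ of $\mathsf H(b)$ onto its positive and negative subspaces have derivatives bounded by $P$. Put $\varrho=P^{-10}$.

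\begin{lem}\label{lem:admissible}
There is $K$ such that, for large $m$, all the pairs $(p(b,\eta),\tau)$ with $b\in B$ and $|\eta|\leq2\varrho$ are admissible for $\eps=e^{-m}$.
\end{lem}

\begin{proof}
Here $L=m$. The points are $c/m$-separated, the weights are bounded above and below, and $\lambda=1+O(m^{-1}\log m)$. This gives (A1).

We have $\M\tau=0$, and the Hessian of $\Psi$ on $\mathcal X_a$ is $2m^{-2}\langle(\M+I)\alpha,\alpha\rangle-4m^{-1}\lambda'\langle a,\alpha\rangle$. Its invertibility gives a polynomial bound for the inverse of $\M+I$ on $a^\perp$. Since $(\M+I)a=a$, this gives (A2).

The measures $m^{-1}\sum_ja_j\delta_{p_j}$ converge weakly to the measure $\mu$ of the profile, and a disc of radius $d$ contains at most $C(1+dm)$ of the points. Together with their separation, this shows that $m^{-1}\sum_ja_jG(\cdot,p_j)\to\phi$ uniformly on the set at distance at least $e^{-\sqrt m}$ from the $p_j$. Since $\inf\phi>0$, (A3) holds on that set. Closer to the $p_j$ it follows from \eqref{eq:Phi}.
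\end{proof}

\subsection{A critical point}

We now regard the function $\mathcal F$ of Proposition~\ref{prop:glue} as a function of $(b,\eta)$. Its domain is connected, so there is a constant $C_0$ with $C_0-\mathcal F=\pi\sum_j\tau_j^2+\tO(\eps^{5/2})$ in $C^1$. Define $\mathcal E$ by replacing $\sum_j\tau_j^2$ with $(C_0-\mathcal F)/\pi$ in the last expression of \eqref{eq:critvalue}. Then $\mathcal E$ has the same critical points as $\mathcal F$, and
\[
\|\mathcal E-\mathcal E_0\|_{C^1}\leq e^{-m/3}.
\]

\begin{lem}\label{lem:critical}
The function $\mathcal E$ has a critical point in $Q=\{(b,\eta):|\Pi_\pm(b)\eta|\leq\varrho\}$ with $b\notin\partial B$.
\end{lem}

\begin{proof}
We use Wa\.zewski's retraction argument (see \cite{Co}) for the flow
\[
\dot\eta=\nabla_\eta\mathcal E,\qquad \dot b=\varrho\,\nabla_b\mathcal E,
\]
along which $\mathcal E$ increases. On $Q$,
\[
\tfrac12\tfrac d{dt}|\Pi_\pm\eta|^2=\langle\mathsf H\Pi_\pm\eta,\Pi_\pm\eta\rangle+O\big(P^2\varrho^3+\varrho e^{-m/3}\big).
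\]
So the flow crosses the face $|\Pi_+\eta|=\varrho$ transversally outward, and the face $|\Pi_-\eta|=\varrho$ transversally inward.

Consider the orbits starting in the disc $\mathsf D=\{(b_0,\eta):\Pi_-\eta=0,\ |\eta|\leq\varrho\}$. On $Q$ we have $\mathcal E(b,\eta)=\mathcal E_0(b,0)+o(m^{-2})$. By \eqref{eq:margin}, these orbits stay a positive distance from $\partial B$ while they remain in $Q$. They can therefore leave $Q$ only through $|\Pi_+\eta|=\varrho$.

Suppose that they all leave. Then the exit point depends continuously on the initial point. Lift the flow to the universal cover of $B$, which is convex, and trivialize the bundle of the ranges of $\Pi_+$ over it. The $\Pi_+$ component of the exit point then defines a retraction of $\mathsf D$ onto its boundary, which is impossible. Hence some orbit stays in the compact set $Q$ for all time, and it accumulates at a critical point.
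\end{proof}

We claim that this point is critical for $\mathcal F$ on all of $\mathcal C$. Consider the slice of configurations satisfying $\sum_l(\theta_l-\theta_l^0)=0$ and, if $r=3$, the condition on the middle row in the definition of $\mathcal X$. This slice is $\Gamma$-invariant, and $(b,\eta)$ are local coordinates on its fixed set. Since $\mathcal F$ is $\Gamma$-invariant, averaging shows that $d\mathcal F$ vanishes on the tangent space of the slice.

Rotation about the polar axis changes $\sum_l\theta_l$ and leaves the coordinates $s$ fixed. The rotations about horizontal axes change $s$ at the rate $\cosh s\cos(\theta-\theta_0)$, and so generate the modes $\pm1$ of $\xi^s$ on the middle row. Hence the slice is transverse to the orbit of $SO(3)$. The claim follows from the invariance of $\mathcal F$.

Proposition~\ref{prop:glue} now gives a closed connected embedded self-shrinker $M$ of genus $N-1$ with $\Gamma\subset\Sym(M)$.

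\subsection{The symmetry group}

\begin{lem}\label{lem:sym}
For large $m$ we have $\Sym(M)=\Gamma$.
\end{lem}

\begin{proof}
Let $\gamma\in\Sym(M)$. First, $\gamma$ fixes the origin; see \cite[\S5]{Pa}. Indeed, the shrinker equations for $M$ and $\gamma M$ show that the vector $\gamma(0)$ is everywhere tangent to $M$, while it is normal where $\langle X,\gamma(0)\rangle$ is largest.

Therefore $\gamma$ permutes the waists of $M$, and also their barycenters, which are $2p_j+o(1)$ as $m\to\infty$. The extra necks are distinguished as those at a definite distance from all the other necks. So $\gamma$ preserves the set of extra necks and the set of necks in the rows. The latter converges to a union of $r$ parallel circles. Thus $\gamma$ is within $o(1)$ of a map $(s,\theta)\mapsto(\pm s,\pm\theta+c)$.

By \eqref{eq:box}, two extra necks belong to the same cluster exactly when they are near the same ridge and less than $4h$ apart in longitude. Hence $\gamma$ permutes the clusters. After composing with an element of $\Gamma$, we may assume that it preserves the cluster $\mathsf C$. The three differences of longitude in this cluster are within $h/5$ of $h$, $2h$, and $3h$, so $\gamma$ fixes each of its three barycenters. They are close to three separated points on a parallel circle other than the equator, and are therefore linearly independent. We conclude that $\gamma$ is the identity.
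\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:groups}]
Letting $m\to\infty$, and undoing the conjugation of \S\ref{sec:choice}, we obtain Theorem~\ref{thm:groups}. If $\Gamma$ is trivial, no divisibility is required of the $m_i$. Given a large integer $g$, define $m$ by $\sum_i2\beta_im=g-2$, and choose integers $m_i$ within $1$ of $2\beta_im$ whose sum is $g-2$. Then $N=g+1$, so $M$ has genus $g$. This proves Theorem~\ref{thm:main}.
\end{proof}

\end{document}
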